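# Aronson's estimate for arbitrary symmetric Lévy measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a symmetric diffusion with jumps on $\mathbb R^d$ whose measurable, time-dependent coefficients are comparable to those of a symmetric Lévy process with densities $q_t$. We bound its heat kernel above and below by time changes of $q_t$, with no regularity, isotropy or scaling assumption on the Lévy measure. If the diffusion part is non-degenerate, the constants are uniform on bounded time intervals for every Lévy measure. In general they are uniform for all times if and only if $q_t(0)$ is doubling. We also prove the conjecture of Kassmann, Kim and Kumagai on stable processes.

## 1. Introduction

### Setting

Let $a$ be a symmetric non-negative definite $d\times d$ matrix. Let $\nu$ be a symmetric measure on $\mathbb R^d\setminus\{0\}$ with $\int(1\wedge|h|^2)\,\nu(dh)<\infty$. Put
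$$\psi(\xi)=\xi\cdot a\xi+\int(1-\cos\xi\cdot h)\,\nu(dh).$$
We assume that $e^{-t\psi}$ is integrable for all $t>0$, which is automatic if $a$ is positive definite. Define
$$q_t(x)=(2\pi)^{-d}\int e^{i\xi\cdot x-t\psi(\xi)}\,d\xi,\qquad m(t)=q_t(0).$$

Fix $0<\lambda\le\Lambda$. Let $A(s,x)$ (a symmetric matrix) and $\kappa(s,x,y)$ be Borel functions with
$$\lambda a\le A(s,x)\le\Lambda a,\qquad \lambda\le\kappa(s,x,y)=\kappa(s,y,x)\le\Lambda. \tag{1}$$
With $\nabla_hf(x)=f(x+h)-f(x)$, set
$$\mathcal E_s(f,g)=\int\nabla f\cdot A\nabla g\,dx+\frac12\iint\nabla_hf\,\nabla_hg\;\kappa(s,x,x+h)\,\nu(dh)\,dx,$$
and write $\mathcal E_s(f)=\mathcal E_s(f,f)$. This form extends by continuity from the dense subspace $C_c^\infty$ to $V=\{f\in L^2:\int\psi|\hat f|^2<\infty\}$.

By Lions' theorem [LM, Ch. 3], for each $f\in L^2$ there is a unique $u\in L^2(0,t;V)\cap H^1(0,t;V')$ with
$$\partial_su+\mathcal E_s(u,\cdot)=0,\qquad u(0)=f.$$
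The *heat kernel* is defined by $u(t,y)=\int f(x)p_t(x,y)\,dx$. For time-independent coefficients it is the transition density of the Markov process of the Dirichlet form $(\mathcal E,V)$. Our bounds on $p_t$ hold for a.e. $(x,y)$, and hence everywhere when $p_t$ is continuous.

### Previous results

For $\nu=0$, two-sided Gaussian bounds are due to Aronson [Ar].

Chen and Kumagai [CK10, Theorem 1.4] treat time-independent coefficients with $a=I$ and $\nu(dh)=dh/(|h|^d\phi(|h|))$. They assume
$$c^{-1}(R/r)^{\beta_1}\le\phi(R)/\phi(r)\le c(R/r)^{\beta_2}\quad(r<R),\qquad 0<\beta_1\le\beta_2<2. \tag{2}$$
With $r=|x-y|$, they bound $p_t(x,y)$ above and below by multiples of
$$t^{-d/2}\wedge\phi^{-1}(t)^{-d}\wedge\Big(t^{-d/2}e^{-cr^2/t}+\frac t{r^d\phi(r)}\Big), \tag{3}$$
with different values of $c$ in the two bounds.

The strongest extensions I know of are the following. Chen, Kumagai and Wang [CKW] work on metric measure spaces, keeping two-sided polynomial scaling of $\phi$. Chen, Kim, Kumagai and Wang [CKKW] work on inner uniform domains and allow an extra factor $e^{-c|h|^\beta}$, or finite range. In both papers the jump measure has a density with radial bounds of a prescribed shape. The same is true of the pure jump results [CK03, CK08, CKK, BKKL].

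Beyond radial kernels, two-sided bounds for measurable coefficients are known for particular pure jump models: jumps along the coordinate axes [Xu, KKK, KiW], jumps in cones [Ka], and certain direction-dependent kernels [KaK]. Kassmann, Kim and Kumagai [KKK] conjectured that if $Z$ is *any* non-degenerate $\alpha$-stable process, then a symmetric process with comparable jump intensity has a heat kernel comparable to that of $Z$. To my knowledge this has remained open.

### New results

Define
$$N(T)=\int_0^1\log\frac{m(b^2T)}{m(T)}\,db\in[0,\infty].$$
This is an effective dimension at time $T$. For Brownian motion it equals $d$.

**Theorem 1.** *For each $\varepsilon\in(0,1)$ there is a constant $C$, depending only on $\varepsilon$ and $\Lambda/\lambda$, with the following property. If (1) holds and $N(2\Lambda t)<\infty$, then $p_t$ exists and*
$$e^{-CN(2\Lambda t)}\,q_{(1-\varepsilon)\lambda t}(y-x)\le p_t(x,y)\le e^{CN(2\Lambda t)}\,q_{(1+\varepsilon)\Lambda t}(y-x).$$

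The constant $C$ does not depend on $d$, $a$ or $\nu$. The time factors $\lambda$ and $\Lambda$ are optimal, as the Gaussian examples $A=\lambda a$ and $A=\Lambda a$ show.

Say that *Aronson's estimate holds on an interval $J$* if for each $\varepsilon\in(0,1)$ there is $K$ such that
$$K^{-1}q_{(1-\varepsilon)\lambda t}(y-x)\le p_t(x,y)\le Kq_{(1+\varepsilon)\Lambda t}(y-x),\qquad t\in J. \tag{4}$$

**Corollary 2.**

1. *If $a$ is positive definite, Aronson's estimate holds on every interval $(0,T]$, for every symmetric Lévy measure $\nu$.*
2. *Aronson's estimate holds on $(0,\infty)$ if and only if $\sup_{t>0}m(t)/m(2t)<\infty$.*
3. *This doubling condition holds if $a$ is positive definite and $\int|h|^2\,\nu(dh)<\infty$. It also holds, for any $a$, if*
$$\nu(E)=\int_{S^{d-1}}\int_0^\infty \mathbf 1_E(r\theta)\,\frac{dr}{r\phi_\theta(r)}\,\omega(d\theta),$$
*where $\omega$ is any measure and the functions $\phi_\theta:(0,\infty)\to(0,\infty]$ satisfy $\phi_\theta(K_0r)\ge2\phi_\theta(r)$ for some $K_0\ge2$ and all $r,\theta$.*

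The setting of [CK10, Theorem 1.4] is the case of part 3 in which $\omega$ is uniform and $\phi_\theta=\phi$. We remove isotropy, absolute continuity, the upper scaling bound in (2) and time independence. For bounded times we remove the lower scaling bound as well.

For an explicit new case, take $a=I$ and let $\nu$ have density $|h_i|^{-1-\alpha_i}$ on the $i$-th coordinate axis for $i\le k$, with arbitrary $\alpha_i\in(0,2)$, and no other mass. Then $q_t$ is a product. By (4) and the one-dimensional case of (3), for all $t>0$ the kernel $p_t(x,x+z)$ has upper and lower bounds of the form
$$C\prod_{i\le k}\Big[t^{-1/2}\wedge t^{-1/\alpha_i}\wedge\Big(t^{-1/2}e^{-cz_i^2/t}+\frac t{|z_i|^{1+\alpha_i}}\Big)\Big]\prod_{i>k}t^{-1/2}e^{-cz_i^2/t}.$$

For stable processes the time change can be removed. This proves the conjecture of [KKK].

**Theorem 3.** *Let $a=0$, $\alpha\in(0,2)$ and*
$$\nu(E)=\int_{S^{d-1}}\int_{\mathbb R}\mathbf 1_E(r\theta)\,|r|^{-1-\alpha}\,dr\,\omega(d\theta),$$
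*where $\omega$ is any finite measure whose support spans $\mathbb R^d$. Put $\eta(dh)=(1\wedge|h|^{1+\alpha})\,\nu(dh)$. Under (1), for all $t>0$,*
$$p_t(x,y)\asymp q_t(y-x)\asymp t^{-d/\alpha}\,\eta^{*d}\big(B(t^{-1/\alpha}(y-x),1)\big),$$
*with constants depending only on $\nu,\lambda,\Lambda$.*

For earlier estimates of general stable and Lévy densities, see [Wa, Kn].

### Method

The proof uses no explicit estimate of $q_t$. It rests on an inequality found by Regev and Stephens-Davidowitz [RS] for lattice Gaussians and transferred by Price [Pr] to abelian Cayley graphs. We prove the version we need by Ginibre's duplication argument [Gi].

From it we derive an inequality of Li–Yau type [LY]. This allows a Lévy kernel itself to serve as the weight in Davies' method [Da]. Kassmann and Weidner [KW] discuss the role of such an inequality and show that its most direct non-local analogue fails.

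Large jumps are added as in Meyer's construction [Me]. We condition on them and absorb them into time-dependent coefficients, a device related to one of Krylov and Priola [KP]. The lower bound combines Nash's logarithmic functional [Na] with Föllmer's entropy-minimizing process [Fö].

The argument uses the group structure of $\mathbb R^d$, so it does not cover the more general state spaces of [CKW, CKKW].

## 2. The reference kernel on a torus

Replace $(a,\nu)$ by $\lambda t(a,\nu)$, rescale the coefficients accordingly, and rescale time by $t$. This reduces Theorem 1 to the case $\lambda=t=1$, with $\Lambda$ replaced by $\Lambda/\lambda$.

In Sections 2–4 we prove that case for smooth coefficients on a torus. Section 5 passes to $\mathbb R^d$.

Let $\mathbb T=\mathbb R^d/R\mathbb Z^d$ with Lebesgue measure, and let $\Gamma=(2\pi/R)\mathbb Z^d$. Assume that $a$ is positive definite and that $\nu$ has finite total mass $|\nu|$. Let
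$$L_sf=\operatorname{div}(A\nabla f)+\int\nabla_hf(x)\,\kappa(s,x,h)\,\nu(dh),$$
where $a\le A\le\Lambda a$ and $1\le\kappa(s,x,h)=\kappa(s,x+h,-h)\le\Lambda$. Here the last argument of $\kappa$ is the jump vector $h\in\mathbb R^d$. The coefficients are smooth in $x\in\mathbb T$ and piecewise smooth in $s$, with bounds on derivatives uniform in $h$. We write $L^0$ and $\mathcal E^0$ for the case $A=a$, $\kappa=1$.

The jump part is bounded on every Sobolev space. By standard parabolic theory, the evolution operators $P_{s,t}$ therefore have kernels $p(s,x;t,y)$ that are smooth in $(x,y)$ and have mass one. They are strictly positive, because they dominate $e^{-\Lambda|\nu|(t-s)}$ times the kernel of the diffusion part.

A *Lévy kernel* is a function
$$Q(x)=R^{-d}\sum_{\xi\in\Gamma}e^{i\xi\cdot x-\chi(\xi)},$$
where $\chi$ is a symmetric Lévy exponent with positive definite Gaussian part. It is a smooth, positive, even probability density with its maximum at $0$. In Sections 2–4, $q_t$ is the Lévy kernel with exponent $t\psi$, and
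$$m(t)=q_t(0),\qquad \rho_t=q_t/m(t).$$

**Lemma 4.** *Let $Q$ be a Lévy kernel and $\rho=Q/Q(0)$.*

(i) $\rho(x+h)\rho(x-h)\ge\rho(x)^2\rho(h)^2$.

(ii) *For every symmetric probability measure $\pi$, $(Q*\pi)(x)\ge\rho(x)\,(Q*\pi)(0)$. In particular $\rho_t(x)$ is non-decreasing in $t$.*

(iii) $\rho_{s+t}(x+y)\ge\rho_s(x)\rho_t(y)$.

*Proof.* (i) Let $\nu_\chi$ be the Lévy measure of $\chi$. The kernel
$$B(\xi,\xi')=\int(1-\cos\xi\cdot h)(1-\cos\xi'\cdot h)\,\nu_\chi(dh)$$
is positive semidefinite, and
$$\chi(\xi+\xi')+\chi(\xi-\xi')=2\chi(\xi)+2\chi(\xi')-2B(\xi,\xi').$$
For $x,y\in\mathbb R^d$ let $K(x,y)=Q(x+y)Q(x-y)$. Indexing the two Fourier series by $\xi-\xi'$ and $\xi+\xi'$ gives
$$K(x,y)=R^{-2d}\sum_{\xi,\xi'\in\frac12\Gamma}e^{2i\xi\cdot x-2\chi(\xi)}\,e^{-2i\xi'\cdot y-2\chi(\xi')}\,\mathbf 1_{\{\xi-\xi'\in\Gamma\}}\,e^{2B(\xi,\xi')}.$$
The indicator of an equivalence relation is positive semidefinite. By the Schur product theorem, so is its product with $e^{2B}$. Hence $K$ is positive semidefinite, and $K(x',y')^2\le K(x',x')K(y',y')$. Take $x'=(x+h)/2$ and $y'=(x-h)/2$.

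(ii) By (i) and the AM–GM inequality, $\frac12(Q(x+h)+Q(x-h))\ge\rho(x)Q(h)$. Integrate against $\pi(dh)$.

(iii) Write $q_{s+t}(x+y)=\int q_s(x+h)q_t(y-h)\,dh$ and average the integrand over $\pm h$. By AM–GM and (i), the integral is at least
$$\rho_s(x)\rho_t(y)\int q_sq_t=\rho_s(x)\rho_t(y)\,m(s+t).\qquad\square$$

### Conventions and the splitting of jumps

Put
$$\delta=\frac{\varepsilon}{20\Lambda},\qquad t_0=5\Lambda\delta,\qquad N=N(2\Lambda),\qquad m_*=m(2\Lambda).$$
In Sections 2–4, constants $C$ depend only on $\varepsilon$ and $\Lambda$, and **$X\lesssim Y$ means $X\le e^{CN}Y$.**

Since $m$ is decreasing, a change of variable gives, for $0<s\le2\Lambda$,
$$0\le\log\frac{m(s)}{m_*}\le\int_0^1\log\frac{m(b^2s)}{m_*}\,db\le\sqrt{2\Lambda/s}\;N. \tag{5}$$

Split $\nu=\tilde\nu+\mu$, where $\tilde\nu$ is the restriction of $\nu$ to
$$\{h:\ \rho_\delta(h)^{-2}\le1+\delta\}.$$
Thus the size of a jump is measured by the reference kernel. A tilde, as in $\tilde L_s,\tilde{\mathcal E}_s,\tilde p,\tilde\psi$, means that $\nu$ is replaced by $\tilde\nu$.

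Since $q_\delta$ is maximal at $0$ and $\log m$ is convex,
$$\int(1-\rho_\delta)\,d\nu\le-\frac{L^0q_\delta(0)}{q_\delta(0)}=-\frac{m'(\delta)}{m(\delta)}\le\frac2\delta\log\frac{m(\delta/2)}{m(\delta)}.$$
Together with (5), this gives the first of the bounds
$$|\mu|\le CN,\qquad \mathcal E^0(F)\le\tilde{\mathcal E}_s(F)+2|\mu|\,\|F\|_2^2. \tag{6}$$
The second follows from $A\ge a$, $\kappa\ge1$ and $\|\nabla_hF\|_2\le2\|F\|_2$.

For $\sigma\ge0$, let $Q_\sigma$ be the Lévy kernel with exponent $\delta\psi+\sigma\tilde\psi$. Lemma 4(ii) and comparison of exponents give
$$\rho_\delta\le Q_\sigma/Q_\sigma(0)\le\rho_{\delta+\sigma},\qquad m(\delta+\sigma)\le Q_\sigma(0)\le m(\delta). \tag{7}$$
Our weight is $W_\sigma=Q_\sigma/Q_\sigma(0)^2$. Write $\zeta(r)=\cosh r-1$.

**Lemma 5 (Li–Yau inequality).** *For $W=W_\sigma$,*
$$\nabla\log W\cdot a\nabla\log W+\int\zeta(\nabla_h\log W)\,\tilde\nu(dh)\le(1+\delta)\,\partial_\sigma\log W.$$

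*Proof.* Write $Q=Q_\sigma$. Then
$$\partial_\sigma\log W(x)=\frac{\tilde L^0Q(x)}{Q(x)}-2\,\frac{\tilde L^0Q(0)}{Q(0)}.$$
We compare the diffusion and jump parts separately.

Letting $h\to0$ in Lemma 4(i) gives $D^2\log Q(x)\ge D^2\log Q(0)$. Taking the trace against $a$, with $\Delta_a=\operatorname{div}(a\nabla)$, we get
$$0\le\nabla\log Q\cdot a\nabla\log Q\,(x)\le\frac{\Delta_aQ(x)}{Q(x)}-\frac{\Delta_aQ(0)}{Q(0)}.$$
This suffices for the diffusion part, since $\Delta_aQ(0)\le0$.

For the jump part, put
$$X_\pm=\frac{Q(x\pm h)}{Q(x)},\qquad Z=\frac{X_++X_-}2,\qquad \rho=\frac{Q(h)}{Q(0)}.$$
Lemma 4(i) gives $X_+X_-\ge\rho^2$, and so $Z\ge\rho$. By (7), $1\le\rho^{-2}\le1+\delta$ for $\tilde\nu$-a.e. $h$. Therefore
$$\begin{aligned}
\frac{\zeta(\log X_+)+\zeta(\log X_-)}2&=\frac Z2\Big(1+\frac1{X_+X_-}\Big)-1\\
&\le(Z-\rho)\frac{1+\rho^{-2}}2+\frac{(1-\rho)^2}{2\rho}\\
&\le(1+\delta)\big[(Z-1)+2(1-\rho)\big].
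\end{aligned}$$
Integrate against the symmetric measure $\tilde\nu$. $\square$

### Two standard tools

The first is a logarithmic Sobolev inequality. For smooth $F>0$ with $\|F\|_2=1$, and every $\tau>0$,
$$\int F^2\log F^2\le\tau\,\mathcal E^0(F)+\log m(\tau). \tag{8}$$
To see this, give each point of $\Gamma$ mass $R^{-d}$. Differentiating the Hausdorff–Young inequality at exponent $2$, as in [Hi], gives $\int F^2\log F^2\le-\int_\Gamma|\hat F|^2\log|\hat F|^2$. By Jensen's inequality, the right side is at most $\tau\int_\Gamma\psi|\hat F|^2+\log\int_\Gamma e^{-\tau\psi}$.

The second is an identity. For smooth $F,u>0$ and $\varphi=\log(u/F)$, expanding $-\mathcal E_s(Fe^{\varphi},Fe^{-\varphi})$ gives
$$\int F^2\frac{L_su}u=-\mathcal E_s(F)+\int F^2\,\nabla\varphi\cdot A\nabla\varphi+\iint F(x)F(x+h)\,\zeta(\nabla_h\varphi)\,\kappa\,\nu(dh)\,dx. \tag{9}$$
This uses only the symmetry of the coefficients, so it also applies to $\tilde L_s$ and to $L_s-L^0$.

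## 3. The upper bound

We first record an elementary inequality. For $|\beta|<1$ and $r,\theta\in\mathbb R$,
$$\zeta(\theta-\beta r)\le|\beta|\,\zeta(r)+\frac{\zeta(\theta)\cosh r}{1-|\beta|}. \tag{10}$$
Indeed, the addition formula and the power series of $\cosh$ and $\sinh$ give
$$\zeta(\theta-\beta r)\le\beta^2\zeta(r)+\zeta(\theta)\cosh r+|\beta|\,|\sinh r\sinh\theta|.$$
Let $b=1-|\beta|\in(0,1]$. Since $\sinh^2=\zeta(\zeta+2)$,
$$|\sinh r\sinh\theta|\le\frac b2\zeta(r)(\zeta(\theta)+2)+\frac1{2b}\zeta(\theta)(\zeta(r)+2)\le b\,\zeta(r)+\frac1b\zeta(\theta)\cosh r.$$
Combining the two displays proves (10).

**Proposition 6.** *Let $\sigma_1=(1+\delta)(1+2\delta)\Lambda$. For all $x,y\in\mathbb T$,*
$$\tilde p(0,x;1,y)\lesssim Q_{\sigma_1}(y-x), \tag{11}$$
$$\int\frac{\tilde p(0,x;s,z)^2}{\rho_{t_0}(z-x)^2}\,dz\lesssim m_*\qquad(\delta\le s\le2\delta). \tag{12}$$

*Proof.* Translating the coefficients, we may take $x=0$. Define
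$$\beta(s)=\begin{cases}-1+\sqrt{s/\delta},&0\le s\le\delta,\\ 0,&\delta\le s\le1-\delta,\\ 1-\sqrt{(1-s)/\delta},&1-\delta\le s\le1,\end{cases}$$
and
$$b=1-|\beta|,\qquad k=\frac2{1-\beta},\qquad \sigma(s)=(1+\delta)\Lambda\int_0^s\frac{ds'}{b(s')}.$$
The exponent $k$ increases from $1$ to $\infty$ and equals $2$ on $[\delta,1-\delta]$. Moreover
$$\sigma(1)=\sigma_1,\qquad \delta+\sigma_1\le(1+\varepsilon)\Lambda,\qquad \delta+\sigma(2\delta)\le t_0.$$

Let $u$ solve $\partial_su=\tilde L_su$ with smooth positive initial data. Put
$$W=W_{\sigma(s)},\qquad v=u/W,\qquad F=v^{k/2}/\|v^{k/2}\|_2.$$
Since $k'/k^2=\beta'/2$, for all but finitely many $s\in(0,1)$ we have
$$\frac d{ds}\log\|v\|_k=\frac{\beta'}2\int F^2\log F^2+\int F^2\frac{\tilde L_su}u-\sigma'\int F^2\,\partial_\sigma\log W. \tag{13}$$

Apply (9) to the middle term. Here $\varphi=\log W-\beta\log F+\text{const}$. For the diffusion part, convexity of $X\mapsto X\cdot AX$ gives
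$$F^2\,\nabla\varphi\cdot A\nabla\varphi\le|\beta|\,\nabla F\cdot A\nabla F+b^{-1}F^2\,\nabla\log W\cdot A\nabla\log W.$$
For the jump part, (10) with $r=\nabla_h\log F$ and $\theta=\nabla_h\log W$ gives
$$F(x)F(x+h)\,\zeta(\nabla_h\varphi)\le\frac{|\beta|}2(\nabla_hF)^2+\frac{F(x)^2+F(x+h)^2}{2b}\,\zeta(\nabla_h\log W).$$
Now use the symmetry $(x,h)\mapsto(x+h,-h)$, the bounds $A\le\Lambda a$ and $\kappa\le\Lambda$, and Lemma 5. We obtain
$$\int F^2\frac{\tilde L_su}u\le-b\,\tilde{\mathcal E}_s(F)+\frac{(1+\delta)\Lambda}b\int F^2\,\partial_\sigma\log W.$$
The last term cancels the last term of (13). By (6),
$$\frac d{ds}\log\|v\|_k\le\frac{\beta'}2\int F^2\log F^2-b\,\mathcal E^0(F)+2|\mu|.$$

On the middle interval, $\beta'=0$. On the two outer intervals, $\beta'=1/(2\delta b)$, and we apply (8) with $\tau=4\delta b^2$. In all cases,
$$\frac d{ds}\log\|v\|_k\le\frac{\beta'}2\log m(4\delta b^2)+2|\mu|.$$
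By (5), on each outer interval the first term integrates to
$$\frac12\int_0^1\log m(4\delta b^2)\,db\le\frac12\log m_*+CN.$$
As $v$ is continuous on $[0,1]\times\mathbb T$, we conclude that
$$\|v_s\|_2\lesssim m_*^{1/2}\|v_0\|_1\quad(\delta\le s\le2\delta),\qquad \|v_1\|_\infty\lesssim m_*\|v_0\|_1.$$

Let $u_0$ tend to the unit mass at $0$. Then $\|v_0\|_1\to1/W_0(0)=m(\delta)\lesssim m_*$. By (7), we have $W_{\sigma_1}\le Q_{\sigma_1}/m_*^2$, and $W_{\sigma(s)}\le\rho_{t_0}/m_*$ for $s\le2\delta$. These give (11) and (12). $\square$

**Proof of the upper bound on $\mathbb T$.** Let $S_hf=f(\cdot-h)$. For $u\ge0$,
$$L_su\le\tilde L_su+\Lambda\int S_hu\,\mu(dh).$$
Iterating Duhamel's formula gives, on non-negative functions,
$$P_{0,1}\le\sum_{n\ge0}\Lambda^n\int_{0<s_1<\dots<s_n<1}\int\tilde P_{s_n,1}S_{h_n}\tilde P_{s_{n-1},s_n}\cdots S_{h_1}\tilde P_{0,s_1}\;\mu^{\otimes n}(dh)\,ds.$$
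The remainder after $n$ steps has norm at most $(\Lambda|\mu|)^n/n!$ on $L^\infty$, so it tends to zero.

Put $z_j=h_1+\dots+h_j$. The product under the integral equals
$$S_{z_n}\,\big(S_{-z_n}\tilde P_{s_n,1}S_{z_n}\big)\cdots\big(S_{-z_1}\tilde P_{s_1,s_2}S_{z_1}\big)\,\tilde P_{0,s_1}.$$
Apart from the first factor $S_{z_n}$, this is the evolution operator from time $0$ to time $1$ of a single equation. Its coefficients are those of $\tilde L_s$, translated by $z_j$ on the $j$-th time interval. They satisfy all our assumptions, so (11) applies. The kernel of the product is therefore $\lesssim Q_{\sigma_1}(y-x-z_n)$, with a constant independent of $n$, the $s_j$ and the $h_j$.

Let $\pi$ be the compound Poisson law with Lévy measure $\Lambda\mu$. Summing over $n$ gives
$$p(0,x;1,y)\lesssim e^{\Lambda|\mu|}\,(Q_{\sigma_1}*\pi)(y-x).$$
The Lévy kernel $Q_{\sigma_1}*\pi$ has exponent $\chi=\delta\psi+\sigma_1\tilde\psi+\Lambda(\psi-\tilde\psi)$. Since $\Lambda\le\sigma_1\le(1+\varepsilon)\Lambda-\delta$, the difference $(1+\varepsilon)\Lambda\psi-\chi$ is a symmetric Lévy exponent. Lemma 4(ii) now gives $Q_{\sigma_1}*\pi\le m(\delta)\,\rho_{(1+\varepsilon)\Lambda}$. By (5) and (6),
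$$p(0,x;1,y)\lesssim q_{(1+\varepsilon)\Lambda}(y-x).\qquad\square$$

## 4. The lower bound

For smooth positive probability densities, write
$$\operatorname{Ent}(f\,|\,u)=\int f\log(f/u)\ge0,\qquad I(f)=\mathcal E^0(\sqrt f).$$
The functional $I$ is translation invariant. It is also convex, because $(y,z)\mapsto z\cdot az/y$ and $(y,y')\mapsto(\sqrt y-\sqrt{y'})^2$ are convex. Hence $I(f*\pi)\le I(f)$ for every probability measure $\pi$.

**Lemma 7.** *Let $u_s$, $s_0\le s\le s_0+T$, be smooth positive probability densities solving $\partial_su=L_su$. For all smooth positive probability densities $f,g$,*
$$\operatorname{Ent}(f*g\,|\,u_{s_0+T})\le\operatorname{Ent}(f\,|\,u_{s_0})+\operatorname{Ent}(g\,|\,q_T)+\Lambda T\,I(f).$$

*Proof.* Take $s_0=0$, and let $q_0$ be the unit mass at $0$. Put
$$G_s=q_{T-s}*(g/q_T),\qquad \gamma_s=\log G_s,\qquad \pi_s=G_s\,q_s.$$
Then $\partial_sG=-L^0G$ and $G_0(0)=1$. The $\pi_s$ are probability measures, with $\pi_0=q_0$ and $\pi_T=g$.

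The expression
$$\mathcal H(\varphi)=e^{-\varphi}L^0e^\varphi=\operatorname{div}(a\nabla\varphi)+\nabla\varphi\cdot a\nabla\varphi+\int(e^{\nabla_h\varphi}-1)\,\nu(dh)$$
is pointwise convex in $\varphi$. Its derivative at $\gamma_s$ is the linear operator
$$\mathcal M_s\varphi=G_s^{-1}\big(L^0(G_s\varphi)-\varphi L^0G_s\big).$$
Since $\partial_s\gamma=-\mathcal H(\gamma)$, convexity gives, for every smooth $\varphi$,
$$\mathcal M_s\varphi-\mathcal H(\varphi)\le\mathcal M_s\gamma-\mathcal H(\gamma)=(\partial_s+\mathcal M_s)\gamma. \tag{14}$$
Also, since $\partial_sq=L^0q$ and $L^0$ is symmetric,
$$\frac d{ds}\int\varphi_s\,d\pi_s=\int(\partial_s+\mathcal M_s)\varphi_s\,d\pi_s. \tag{15}$$

Let $w_s=f*\pi_s$ and $\ell_s=\log(w_s/u_s)$. The operator $L_s-L^0$ has non-negative coefficients, so (9) with $F=\sqrt w$ gives
$$-\int w\,\frac{(L_s-L^0)u}u\le(\mathcal E_s-\mathcal E^0)(\sqrt w)\le\Lambda I(w)\le\Lambda I(f).$$
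Moreover $\int\partial_sw=0$, and $\int(w/u)L^0u=\int uL^0e^\ell=\int w\,\mathcal H(\ell)$. Hence
$$\int w\,\partial_s\ell\le-\int w\,\mathcal H(\ell)+\Lambda I(f).$$

Now write
$$\operatorname{Ent}(w_s\,|\,u_s)=\int f(x)\int\ell_s(x+z)\,\pi_s(dz)\,dx.$$
Differentiate using (15), and use the translation invariance of $\mathcal H$. Then (14) and (15) give
$$\begin{aligned}
\frac d{ds}\operatorname{Ent}(w_s\,|\,u_s)&\le\int f(x)\int(\mathcal M_s-\mathcal H)\big[\ell_s(x+\cdot)\big]\,d\pi_s\,dx+\Lambda I(f)\\
&\le\frac d{ds}\int\gamma_s\,d\pi_s+\Lambda I(f).
\end{aligned}$$
Integrate over $[0,T]$, using $\gamma_0(0)=0$ and $\int\gamma_T\,d\pi_T=\operatorname{Ent}(g\,|\,q_T)$. $\square$

**Lemma 8.** *For each $x\in\mathbb T$ there are $s\in[\delta,2\delta]$ and a smooth positive probability density $f$ such that each of the four quantities*
$$I(f),\qquad \int f\log\frac f{m_*},\qquad \operatorname{Ent}\big(f\,|\,p(0,x;s,\cdot)\big),\qquad -\int f(z)\log\rho_{t_0}(z-x)\,dz$$
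*is at most $CN$.*

*Proof.* Let $\tilde u_s=\tilde p(0,x;s,\cdot)$ and $\rho=\rho_{t_0}(\cdot-x)\le1$. By Hölder's inequality,
$$1=\Big(\int\tilde u_s\Big)^4\le\Big(\int\frac{\tilde u_s^2}{\rho^2}\Big)\Big(\int\tilde u_s^2\Big)\Big(\int\rho\Big)^2.$$
Here $\int\rho=1/m(t_0)\le1/m_*$. With (12), this yields
$$m_*\lesssim\|\tilde u_s\|_2^2\le\int\frac{\tilde u_s^2}{\rho^2}\lesssim m_*\qquad(\delta\le s\le2\delta). \tag{16}$$
Consequently
$$2\int_\delta^{2\delta}\frac{\tilde{\mathcal E}_s(\tilde u_s)}{\|\tilde u_s\|_2^2}\,ds=\log\frac{\|\tilde u_\delta\|_2^2}{\|\tilde u_{2\delta}\|_2^2}\le CN.$$
Choose $s$ at which the integrand is at most its average, and set $f=\tilde u_s^2/\|\tilde u_s\|_2^2$.

The first bound follows from (6). The second then follows from (8) with $\tau=2\Lambda$.

For the third, note that $L_su\ge\tilde L_su-\Lambda|\mu|u$ for $u\ge0$. Thus $p(0,x;s,\cdot)\ge e^{-\Lambda|\mu|}\tilde u_s$ by Duhamel's formula. By (6), (16) and the second bound,
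$$\operatorname{Ent}\big(f\,|\,p(0,x;s,\cdot)\big)\le\Lambda|\mu|+\frac12\int f\log f-\frac12\log\|\tilde u_s\|_2^2\le CN.$$

Finally, Jensen's inequality and (16) give $\int f\log\rho^{-2}\le\log\int f\rho^{-2}\le CN$. $\square$

**Proof of the lower bound on $\mathbb T$.** We may take $x=0$. Put
$$u_s=p(0,0;s,\cdot),\qquad u^*_s=p(1-s,\cdot\,;1,y).$$
Since each $L_s$ is symmetric, $u^*$ is the fundamental solution started at $y$ for the operators $L_{1-s}$. Lemma 8 gives a pair $(s_1,f)$ for $u$ at the point $0$, and a pair $(s_2,g)$ for $u^*$ at the point $y$.

Set
$$t_1=t_0+2\delta,\qquad T_1=1-t_1-s_1,\qquad T_2=t_1-s_2.$$
Since $2t_0+4\delta\le\varepsilon$, we have $1-\varepsilon+t_0\le T_1\le1$ and $t_0\le T_2\le1$.

Let $w=f*g$. By the Chapman–Kolmogorov equation and Jensen's inequality,
$$\log p(0,0;1,y)=\log\int u_{1-t_1}u^*_{t_1}\ge\int w\log w-\operatorname{Ent}(w\,|\,u_{1-t_1})-\operatorname{Ent}(w\,|\,u^*_{t_1}). \tag{17}$$
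We estimate the three terms in turn.

By Lemma 4(iii), $q_{2t_0}(z+z'-y)\ge m_*\,\rho_{t_0}(z)\rho_{t_0}(z'-y)$. Non-negativity of relative entropy and Lemma 8 give
$$\int w\log w\ge\iint f(z)g(z')\log q_{2t_0}(z+z'-y)\,dz\,dz'\ge\log m_*-CN.$$

By Lemma 4(ii) and (iii), $q_{T_1}(z)\ge m_*\,\rho_{1-\varepsilon}(y)\rho_{t_0}(z-y)$. Lemmas 7 and 8 give
$$\operatorname{Ent}(w\,|\,u_{1-t_1})\le CN+\operatorname{Ent}(g\,|\,q_{T_1})\le CN-\log\rho_{1-\varepsilon}(y).$$

Finally, $q_{T_2}\ge m_*\,\rho_{t_0}$. Applying Lemma 7 to $u^*$, with the roles of $f$ and $g$ exchanged, gives
$$\operatorname{Ent}(w\,|\,u^*_{t_1})\le CN+\operatorname{Ent}(f\,|\,q_{T_2})\le CN.$$

Inserting these three bounds in (17) and using (5), we obtain
$$q_{1-\varepsilon}(y)\lesssim m_*\,\rho_{1-\varepsilon}(y)\lesssim p(0,0;1,y).\qquad\square$$

## 5. Proof of Theorem 1

We return to $\mathbb R^d$, with $\lambda=t=1$ and $N=N(2\Lambda)<\infty$. The constant $C$ obtained above does not depend on the torus, on $(a,\nu)$, or on the smoothness of the coefficients. It therefore suffices to approximate.

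**Step 1: the reference process.** Choose $r_n\downarrow0$ with $\int_{|h|\le r_n}|h|^2\,d\nu\le1/n$. Let $a_n=a+I/n$, and let $\nu_n$ be the restriction of $\nu$ to $\{r_n<|h|<n\}$. The corresponding exponents satisfy
$$\psi_n\to\psi\ \text{ pointwise},\qquad \psi_n\ge\psi-2\nu(\{|h|\ge n\}).$$
So $m_n(s)\le e^{2s\nu(\{|h|\ge n\})}m(s)$, and $m_n(s)\to m(s)$ by dominated convergence. The corresponding numbers $N_n$ thus satisfy $\limsup N_n\le N$.

Fix $n$. On the torus of side $R$, the on-diagonal value $R^{-d}\sum_{\xi\in\Gamma}e^{-s\psi_n(\xi)}$ is a Riemann sum. Since $\psi_n\ge|\xi|^2/n$, it converges to $m_n(s)$ as $R\to\infty$, and it is at most $C_ns^{-d/2}$ for $R\ge1$ and $s\le2\Lambda$. By dominated convergence, we can choose a side $R_n\ge4n$ for which the torus value of $N(2\Lambda)$ is at most $N_n+1/n$.

**Step 2: the coefficients.** Write $A=a^{1/2}Ma^{1/2}$ with $M$ Borel, symmetric and $I\le M\le\Lambda I$. Put $\bar\kappa(s,z,h)=\kappa(s,z-h/2,z+h/2)$, which is even in $h$. For $s\notin[0,1]$ set $M=I$ and $\bar\kappa=1$.

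Restrict $M$ and $\bar\kappa$ in the space variable to $\Omega_n=[-R_n/2,R_n/2)^d$ and extend them periodically. Mollify in time and space at scale $1/n$, leaving $h$ fixed. Call the results $M_n$ and $\bar\kappa_n$, and set
$$A_n=a^{1/2}M_na^{1/2}+I/n,\qquad \kappa_n(s,x,h)=\bar\kappa_n(s,x+h/2,h).$$
These satisfy the assumptions of Section 2 for $(a_n,\nu_n)$. Moreover $M_n\to M$ a.e., and for each $h$ we have $\kappa_n(s,x,h)\to\kappa(s,x,x+h)$ for a.e. $(s,x)$.

**Step 3: the limit.** Let $0\le f\in C_c^\infty(\mathbb R^d)$. For large $n$, let $u_n$ be the periodic solution for these coefficients, with the periodization of $f$ as initial value. By the energy identity, the functions
$$u_n,\quad a^{1/2}\nabla u_n,\quad n^{-1/2}\nabla u_n;\qquad \mathbf 1_{\{r_n<|h|<n\}}\nabla_hu_n;\qquad u_n(1),$$
each multiplied by $\mathbf 1_{\Omega_n}(x)$, are bounded in $L^2(ds\,dx)$, in $L^2(ds\,dx\,\nu(dh))$ and in $L^2(dx)$ respectively.

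Pass to a subsequence along which they all converge weakly. Let $u$ and $U$ be the limits of $u_n$ and $u_n(1)$. Testing against smooth functions with compact support, away from $h=0$, identifies the limits of $a^{1/2}\nabla u_n$ and $\nabla_hu_n$ as $a^{1/2}\nabla u$ and $\nabla_hu$. By Plancherel's theorem, $u\in L^2(0,1;V)$.

Test the equation for $u_n$ with the periodization of $\varphi\in C_c^\infty([0,1]\times\mathbb R^d)$. For large $n$ this periodization agrees with $\varphi$ on $\Omega_n+B(0,n)$. By dominated convergence, $M_na^{1/2}\nabla\varphi$ and $\kappa_n\nabla_h\varphi$ converge strongly in the spaces above. The term $n^{-1}\iint\nabla u_n\cdot\nabla\varphi$ tends to $0$. Hence
$$\langle U,\varphi(1)\rangle-\langle f,\varphi(0)\rangle-\int_0^1\langle u,\partial_s\varphi\rangle\,ds+\int_0^1\mathcal E_s(u,\varphi)\,ds=0.$$
Since $C_c^\infty$ is dense in $V$, the function $u$ is the solution given by Lions' theorem, and $U=u(1)$.

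The same argument with the constant coefficients $A_n=ca_n$, $\kappa_n=c$ shows that the torus versions of $q_c*f$ converge weakly to $q_c*f$, for each $c>0$. Pointwise inequalities are preserved under weak limits. So Sections 3 and 4 give
$$e^{-CN}q_{1-\varepsilon}*f\le u(1)\le e^{CN}q_{(1+\varepsilon)\Lambda}*f.$$
By the Radon–Nikodym theorem, the positive operator $f\mapsto u(1)$ has a kernel, and this kernel satisfies the stated bounds. $\square$

## 6. Proofs of Corollary 2 and Theorem 3

**Proof of Corollary 2.** (1) If $a$ is positive definite, then $c|\xi|^2\le\psi(\xi)\le C(1+|\xi|^2)$. Hence $c\,e^{-Ct}t^{-d/2}\le m(t)\le Ct^{-d/2}$, and so $N(T)\le C(1+T)$. Apply Theorem 1.

(2) Suppose $m(t)\le Dm(2t)$ for all $t$. Then $m(b^2T)/m(T)\le D^{1+2\log_2(1/b)}$, so $N(T)\le4\log D$ for all $T$, and Theorem 1 gives (4).

Conversely, (4) and the continuity of $q_t$ give $m((1-\varepsilon)\lambda t)\le K^2m((1+\varepsilon)\Lambda t)$ for all $t$. Iterating this gives doubling.

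(3) In the first case $\psi\asymp|\xi|^2$, so $m(t)\asymp t^{-d/2}$. In the second, the substitution $r\mapsto r/K_0$ gives $\psi(K_0\xi)\ge2\psi(\xi)$. Hence $m(t)\le K_0^d\,m(2t)$. $\square$

Theorem 3 needs one more fact: $d+1$ jumps along lines can be replaced by $d$ jumps at bounded cost.

**Lemma 9.** *In the setting of Theorem 3,*
$$\eta^{*(d+1)}\le(d+1)\,8^d\,|\eta|\;\eta^{*d},\qquad \eta^{*d}(dx)\ge c\,(1+|x|)^{-d(1+\alpha)}\,dx.$$

*Proof.* Let $j(r)=1\wedge|r|^{-1-\alpha}$, and let $\eta_\theta$ be the image of $j(r)\,dr$ under $r\mapsto r\theta$. Then $\eta=\int\eta_\theta\,\omega(d\theta)$.

Given $\theta_0,\dots,\theta_d$, choose a non-trivial linear relation $\sum_kc_k\theta_k=0$. For each $i$ with $c_i\ne0$, let $E_i$ be the set of $r\in\mathbb R^{d+1}$ at which $|r_i/c_i|$ is minimal among such indices. These sets cover $\mathbb R^{d+1}$.

For $r\in E_i$ and $k\ne i$, put $r_k'=r_k-c_kr_i/c_i$. Then
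$$\sum_kr_k\theta_k=\sum_{k\ne i}r_k'\theta_k,\qquad |r_k'|\le2|r_k|.$$
In particular $j(r_k)\le8j(r_k')$. The change of variables $r\mapsto(r_i,(r_k')_{k\ne i})$ preserves Lebesgue measure. Integrating out $r_i$ gives
$$\eta_{\theta_0}*\dots*\eta_{\theta_d}\le8^d\,\|j\|_1\sum_{i=0}^d\ \mathop{*}_{k\ne i}\eta_{\theta_k}.$$
Integration against $\omega^{\otimes(d+1)}$ proves the first claim.

Since the support of $\omega$ spans $\mathbb R^d$, there is $c_0>0$ such that $|\det(\theta_1,\dots,\theta_d)|\ge c_0$ on a set of positive $\omega^{\otimes d}$-measure. For such a basis, Cramer's rule shows that the coordinates of $x$ are at most $|x|/c_0$ in absolute value. As $|\det|\le1$, the density of $\eta_{\theta_1}*\dots*\eta_{\theta_d}$ is at least $j(|x|/c_0)^d$. This proves the second claim. $\square$

**Proof of Theorem 3.** For a ball $U$, put $\Phi_U=\mathbf 1_U*\eta^{*d}$. By Lemma 9,
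$$\Phi_U(x)\ge c_U(1+|x|)^{-d(1+\alpha)},\qquad \Phi_U*\eta^{*n}\le C^n\Phi_U. \tag{18}$$
If $U'$ is another ball, the first bound gives $\mathbf 1_{U'}\le C\Phi_U$. Convolving with $\eta^{*d}$ and using the second bound gives $\Phi_{U'}\le C\Phi_U$. So every $\Phi_U$ is comparable to
$$\Phi(x):=\eta^{*d}(B(x,1)).$$

Fix $s>0$. The Lévy measure $\nu-\eta$ is supported in the unit ball, so its exponent is smooth with polynomially bounded derivatives. This exponent is at least $c|\xi|^\alpha-2|\eta|$. The corresponding density $k_s$ at time $s$ is therefore a Schwartz function. Hence $c\,\mathbf 1_U\le k_s\le C\Phi$ for some ball $U$.

We have
$$q_s=e^{-s|\eta|}\sum_{n\ge0}\frac{s^n}{n!}\,k_s*\eta^{*n}.$$
By (18), the sum is at most $C_s\Phi$. The term $n=d$ is at least $c_s\Phi$. Thus $q_s\asymp\Phi$ for each fixed $s$. By scaling,
$$q_{st}(x)=t^{-d/\alpha}q_s(t^{-1/\alpha}x)\asymp t^{-d/\alpha}\,\Phi(t^{-1/\alpha}x),$$
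uniformly in $t$ and $x$.

Finally, $m(t)=m(1)t^{-d/\alpha}$, so $N\equiv2d/\alpha$. Apply Theorem 1 with $\varepsilon=1/2$, and use the last display with $s=\lambda/2$, $s=1$ and $s=3\Lambda/2$. $\square$

**Remark.** In the conjecture of [KKK], the symmetry of the jump intensity forces the Lévy measure of $Z$ to be comparable to its symmetrization. The proof that $q_s\asymp\Phi$ needs only this comparability. So the conclusion also holds when the strictly stable process $Z$ is not assumed to be symmetric.
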